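\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title[The optimal threshold for the sheared magnetic field]{The optimal stability threshold for the 2D sheared magnetic field in the energy space}
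\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Magnetohydrodynamics, magnetic island, enhanced dissipation, stability threshold}

\begin{abstract}
We study the 2D MHD equations on $\T\times\R$, with viscosity $\nu$ and resistivity $\mu$, near the static field $(y,0)$. For $\mu=\nu$, we prove that the nonzero modes of every $L^2$ perturbation of size $c\nu^{2/3}$ decay at the linear rate $\nu^{2/3}$. The size is optimal. Masmoudi and Zhao reached it for data of Gevrey class in $x$, and obtained $\nu^{3/4}$ for Sobolev data. We also treat perturbations above the threshold. If $\mu\le\nu$, then for every perturbation of $L^2$ size $\ep$ the time integral of the energy of the nonzero modes is at most $C\ep^2\mu^{-1}((\mu\nu)^{1/6}+\ep^{1/2})$. For small $\ep$ and $\mu\nu$ both terms are sharp; they are the visco-resistive and Rutherford times of reconnection theory. The proof combines a virial functional, normalized by a weight that depends on the solution, with a normal form for the exchange of energy with the mean fields.
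\end{abstract}
\maketitle

\section{Introduction}
On the cylinder $\Omega=\T\times\R$, $\T=\R/2\pi\mathbb Z$, the incompressible MHD equations read
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\pa_tu+u\cdot\na u-\nu\De u+\na P=B\cdot\na B,\\
&\pa_tB+u\cdot\na B-\mu\De B=B\cdot\na u,\\
&\na\cdot u=\na\cdot B=0.
\end{aligned}\right.
\end{equation}
Here $u$ is the velocity, $B$ the magnetic field, $P$ the total pressure, $\nu>0$ the viscosity and $\mu>0$ the resistivity. We are concerned with the steady state $u=0$, $B=(y,0)$.

This field reverses across the neutral line $y=0$, and it is a basic model of magnetic reconnection \cite{HK}. A perturbation of size $\ep$ has two effects. It excites Alfv\'en waves, which are damped by phase mixing \cite{HP}. It also opens a magnetic island of width $\ep^{1/2}$, which only resistivity can remove. The formal theory goes back to Furth--Killeen--Rosenbluth \cite{FKR} and Rutherford \cite{Ru}; see \cite{FH} for the role of viscosity. For $\mu\le\nu$, it predicts a relaxation time $W/\mu$, where $W$ is the larger of the island width and the visco-resistive length
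\[
\ell=(\mu\nu)^{1/6}.
\]

Many rigorous results on sheared fields concern the linearized ideal equations. Ren--Zhao \cite{RZ} proved damping for monotone fields without zeros. Zhai--Zhang--Zhao \cite{ZZZ} showed that an island forms at a neutral line when the magnetic shear dominates the velocity shear, and Ren--Wei--Zhang \cite{RWZ} showed that it is destroyed in the opposite case. Cai--Han--Zhao \cite{CHZ} proved nonlinear stability of fields without zeros for the viscous non-resistive equations, under symmetry assumptions.

For small $\nu$ and $\mu$, the threshold problem asks for the largest size of perturbation for which the linear decay persists; see \cite{BGM} for the corresponding problem for shear flows. For the field $(y,0)$ with $\mu=\nu$, it was recently studied by Masmoudi--Zhao \cite{MZ}. They proved that the sharp linear decay rate of the nonzero modes is $\nu^{2/3}$, and that this rate persists for perturbations of size
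\begin{itemize}
\item $c\nu^{5/6}$ in $H^s_xL^2_y$ with $s>1/3$;
\item $c\nu^{3/4}$ in $H^s_xL^2_y$ with $s>7/6$;
\item $c\nu^{2/3}$ in a space of Gevrey class $3/2$ in $x$.
\end{itemize}
They also constructed islands of size $\ep$ that survive for a time $c\ep^{1/2}/\nu$. Hence no exponent below $2/3$ is possible.

Two questions remain after their work. Where in $[2/3,3/4]$ does the Sobolev threshold lie? And is $\ep^{1/2}/\nu$ the true relaxation time above the threshold? We answer both, assuming only that the perturbation has finite energy.

Write $B=(y,0)+b$ and $w=(u,b)$. Then
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\pa_tu-y\pa_xb-(b^{(2)},0)-\nu\De u+\na P=b\cdot\na b-u\cdot\na u,\\
&\pa_tb-y\pa_xu+(u^{(2)},0)-\mu\De b=b\cdot\na u-u\cdot\na b,\\
&\na\cdot u=\na\cdot b=0,\qquad w|_{t=0}=w^{in}.
\end{aligned}\right.
\end{equation}
All data are real and divergence free, and we set $\ep=\|w^{in}\|_{L^2}$. The solution is global (Lemma \ref{lem:wp}) and satisfies
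\begin{equation}\label{energy}
\|w(t)\|_{L^2}^2+2\int_0^t\big(\nu\|\na u\|_{L^2}^2+\mu\|\na b\|_{L^2}^2\big)ds=\ep^2.
\end{equation}
We write $f_0$ for the average of $f$ in $x$, and $f_{\neq}=f-f_0$.

\begin{theorem}\label{Th1}
There are absolute constants $\nu_0,\delta,c,C>0$ with the following property. If $0<\mu=\nu\le\nu_0$ and $\ep\le\delta\nu^{2/3}$, then
\begin{equation}\label{decay}
\|w_{\neq}(t)\|_{L^2}\le C\ep\, e^{-c\nu^{2/3}t}\quad\text{for all }t\ge0,
\end{equation}
and
\[
\nu^{1/2}\big\|e^{c\nu^{2/3}t}\na w_{\neq}\big\|_{L^2(0,\infty;L^2)}\le C\ep.
\]
\end{theorem}

The second result has no smallness assumption.

\begin{theorem}\label{Th2}
There is an absolute constant $C$ such that, for all $0<\mu\le\nu$ and all $w^{in}\in L^2$,
\begin{equation}\label{relax}
\int_0^\infty\|w_{\neq}(t)\|_{L^2}^2\,dt\le C\ep^2\,\frac{\min\{1,\ell+\ep^{1/2}\}}{\mu}.
\end{equation}
\end{theorem}

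To state the lower bounds, fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put $\na^\perp=(\pa_y,-\pa_x)$.

\begin{theorem}\label{Th3}
There are absolute constants $c,\ep_0>0$ with the following property. Let $0<\mu\le\nu$, $\ell\le1$, and
\[
u^{in}=0,\qquad b^{in}=-\lambda\na^\perp(\chi(y)\cos x),\qquad\lambda>0.
\]
Then $\|b_{\neq}(t)\|_{L^2}\ge c\ep$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\ep\le\ep_0$ and $0\le t\le c\ep^{1/2}/\mu$;
\item[(ii)] $\ep\le\mu$ and $0\le t\le c\ell/\mu$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\mu=\nu$ and a different profile, part (i) is contained in \cite[Theorem 1.8]{MZ}. Their argument does not need $\mu=\nu$, and we reproduce it for completeness. It shows that, whatever $c$ and $C$ are, \eqref{decay} fails for $\ep=\Lambda\nu^{2/3}$ with $\Lambda$ large and $\nu$ small. Since the profile is fixed and smooth, the threshold for \eqref{decay} is of order exactly $\nu^{2/3}$ in $H^s$ and in $H^s_xL^2_y$, for every $s\ge0$.
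\end{remark}

\begin{remark}
Theorems \ref{Th2} and \ref{Th3} determine the relaxation time up to absolute constants. For $\mu\le\nu$, $\ell\le1$ and $0<r\le1$,
\[
\sup_{0<\|w^{in}\|_{L^2}\le r}\ \frac1{\|w^{in}\|_{L^2}^2}\int_0^\infty\|w_{\neq}(t)\|_{L^2}^2dt\ \approx\ \mu^{-5/6}\nu^{1/6}+\mu^{-1}r^{1/2}.
\]
In this integrated sense, the linear time scale persists exactly up to the size $(\mu\nu)^{1/3}$.
\end{remark}

\begin{remark}
The decay \eqref{decay} is in the energy norm. We do not propagate the higher horizontal norms that are controlled in \cite{MZ}. Above the threshold, and for $\mu<\nu$, we prove the integrated bound \eqref{relax} and make no claim of exponential decay.
\end{remark}

The proof has three ingredients. Let $W=\max\{\ell,\ep^{1/2}\}$, and let $\om$ and $\psi$ be the vorticity and the flux function of $b_{\neq}$.
\begin{itemize}
\item \emph{A virial functional.} We test the vorticity equation with $y(y^2+W^2)^{-1}$ times a Hilbert transform of $\psi$. This bounds the magnetic energy by the kinetic energy and $W\|\na w\|_{L^2}^2$. A second functional bounds the kinetic energy by half of the magnetic energy, with the same error. The latter is a cross term of hypocoercive type \cite{Vi}; an off-diagonal Fourier multiplier is also used in the linear analysis of \cite{MZ}.
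\item \emph{A weight that depends on the solution.} The worst nonlinear term requires the Hilbert transform of $\psi$ to be $O(W^2)$ in $L^\infty$. The energy misses this bound by a logarithm. When the bound fails, however, the energy is spread over many horizontal scales, and the coercive term is much larger than we need. We use this by dividing the functional by a slowly varying weighted energy.
\item \emph{A normal form.} At the size $\nu^{2/3}$, the exchange of energy with the smooth part of the mean fields is too large to be absorbed. We show that it is a time derivative up to admissible errors, in the spirit of \cite{Sh}. One of the two corrections is a regularization of the potential term in the classical tearing mode equation \cite{FKR}.
\end{itemize}
The first two ingredients give Proposition \ref{prop:main}, which holds below and above the threshold and implies Theorem \ref{Th2}. The third turns it into a Lyapunov inequality and gives Theorem \ref{Th1}. No spectral information on the linearized operator is used.

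\medskip
\noindent\textbf{Notations.} The symbols $\|\cdot\|$ and $\lan\cdot,\cdot\ran$ refer to $L^2(\Omega)$, and
\[
\|f\|_*=\sup_y\|f(\cdot,y)\|_{L^2(\T)}.
\]
We write $f_k(y)$ for the Fourier coefficients in $x$, $\hat f(k,\eta)$ for the unitary Fourier transform on $\Omega$, and $p=k^2+\eta^2$. For a function of $y$, a prime is a $y$-derivative, and $\|\cdot\|_A$ is the $L^1$ norm of its Fourier transform. This norm controls $L^\infty$ and is invariant under dilations. The constants implicit in $\lesssim$ are absolute.

\section{A priori estimates}\label{sec:apriori}
By Lemma \ref{lem:wp}, it is enough to consider smooth solutions that decay rapidly in $y$. In this section $W$ is any number such that
\begin{equation}\label{H}
0<W\le W_0,\qquad 0<\mu\le\nu,\qquad \mu\nu\le W^6,\qquad \ep\le W^2,
\end{equation}
where $W_0<1$ is a small absolute constant. In particular $\mu\le W^3$.

The second components of $u_0$ and $b_0$ vanish, and we identify these fields with their first components. Write $u_{\neq}=\na^\perp\phi$ and $b_{\neq}=\na^\perp\psi$, where $\phi,\psi$ have zero average in $x$. With $\curl v=\pa_yv^{(1)}-\pa_xv^{(2)}$, set
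\[
\om=\curl u,\qquad j=\curl b,\qquad e=u^{(2)}b^{(1)}-u^{(1)}b^{(2)}.
\]
Then $\om_{\neq}=\De\phi$, $j_{\neq}=\De\psi$, and \eqref{pert} gives
\begin{equation}\label{vort}
\left\{\begin{aligned}
&\pa_t\psi=y\pa_x\phi+\mu\De\psi-e_{\neq},\\
&\pa_t\om=y\pa_xj+\nu\De\om+b\cdot\na j-u\cdot\na\om.
\end{aligned}\right.
\end{equation}
We call $y\pa_x\phi$ and $y\pa_xj$ the \emph{ideal linear terms}. In Fourier variables they contribute
\begin{equation}\label{ideal}
-k\pa_\eta\hat\phi\quad\text{to }\pa_t\hat\psi,\qquad\qquad -kp^{-1}\pa_\eta(p\hat\psi)\quad\text{to }\pa_t\hat\phi.
\end{equation}

Let $\Pi$ be the orthogonal projection onto the frequencies $k=0$, $|\eta|\le W^{-1/2}$. We decompose
\[
w=\bar w+\tilde w,\qquad \bar w=(\bar u,\bar b)=\Pi w,
\]
and define
\[
E=\|\tilde w\|^2,\qquad D=\frac\nu\mu\|\na\tilde u\|^2+\|\na\tilde b\|^2,
\]
\[
F_u=\||\pa_x|^{1/2}u\|^2,\qquad F_b=\||\pa_x|^{1/2}b\|^2,\qquad F=F_u+F_b.
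\]
The Fourier support of $\tilde w$ and the identity \eqref{energy} give
\begin{equation}\label{EFD}
E\le\ep^2\le W^4,\qquad E\le\|\na\tilde w\|^2\le D,\qquad E\le F+WD,\qquad\int_0^\infty D\,dt\le\frac{\ep^2}{2\mu}.
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{mean}
\|\pa_y^n\bar w\|_A\lesssim\ep W^{-\frac14-\frac n2}\le W^{\frac74-\frac n2},\qquad 0\le n\le4.
\end{equation}
The terms that contain $\bar w$ will be absorbed by means of
\begin{equation}\label{absorb}
W^{1/4}E+W^{3/4}(ED)^{1/2}\lesssim W^{1/4}F+WD,
\end{equation}
which follows from \eqref{EFD}. The embeddings of Lemma \ref{lem:basic} are used throughout.

We begin with the virial functional. Let $\cT$ have the symbol $-i\sgn(k)\mathbf 1_{|k|\le1/W}$, so that $\pa_x\cT$ has the symbol $|k|\mathbf 1_{|k|\le1/W}$. Define
\[
\rho(y)=\frac y{y^2+W^2},\qquad g=\rho\cT\psi,\qquad V=\lan\om,g\ran.
\]

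\begin{lemma}\label{lem:V}
Under \eqref{H}, we have $|V|\lesssim\min\{W^{-1/2}(ED)^{1/2},\,W^{-3/2}E\}$ and
\[
\frac{dV}{dt}\ge F_b-F_u-C\Big(WD+W^{1/4}F+\big(1+W^{-2}\|\cT\psi\|_{L^\infty}\big)(WFD)^{1/2}\Big).
\]
\end{lemma}
\begin{proof}
By scaling, for $n=0,1,2$,
\[
\|\pa_y^n\rho\|_{L^\infty}\lesssim W^{-1-n},\qquad\|\pa_y^n\rho\|\lesssim W^{-\frac12-n},\qquad\|1-y\rho\|\lesssim W^{1/2}.
\]
Since $\|\psi\|_*\lesssim E^{1/2}$, it follows that
\begin{equation}\label{gbounds}
\|g\|\lesssim W^{-1/2}E^{1/2},\qquad\|\pa_xg\|\lesssim W^{-1}E^{1/2},\qquad\|\na g\|\lesssim W^{-3/2}E^{1/2}.
\end{equation}
The two bounds on $V=\lan\om_{\neq},g\ran=-\lan\na\phi,\na g\ran$ follow. We now differentiate $V$ using \eqref{vort}.

\smallskip\noindent\textbf{Step 1.} The ideal linear terms contribute
\[
-\lan j_{\neq},y\rho\,\pa_x\cT\psi\ran+\lan\om_{\neq},y\rho\,\pa_x\cT\phi\ran.
\]
Replacing $y\rho$ by $1$ produces an error bounded by
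\[
CD^{1/2}\|1-y\rho\|\,\|(u^{(2)},b^{(2)})\|_*\lesssim(WFD)^{1/2}.
\]
After this replacement, the expression equals
\[
\sum_{|k|\le1/W}|k|\int\big(|\hat b|^2-|\hat u|^2\big)d\eta\ \ge\ F_b-F_u-WD.
\]

\smallskip\noindent\textbf{Step 2.} The dissipative terms are $\nu\lan\om_{\neq},\De g\ran+\mu\lan\om_{\neq},\rho\cT\De\psi\ran$. We have
\[
\|\De g\|\lesssim W^{-5/2}\|\psi\|_*+W^{-2}\|\pa_y\psi\|+W^{-1}\|\De\psi\|\lesssim W^{-5/2}F^{1/2}+W^{-1}D^{1/2}.
\]
Also $\mu\|\om_{\neq}\|\le\nu\|\om_{\neq}\|\le(\mu\nu D)^{1/2}\le W^3D^{1/2}$. Thus these terms are bounded by $C(WFD)^{1/2}+CW^2D$.

\smallskip\noindent\textbf{Step 3.} The nonlinear terms are
\[
\lan\om,u\cdot\na g\ran-\lan j,b\cdot\na g\ran-\lan\om_{\neq},\rho\cT e\ran.
\]
For $v\in\{u,b\}$, an integration by parts gives
\begin{equation}\label{three}
\lan\curl v,v\cdot\na g\ran=\lan\curl\tilde v,\tilde v\cdot\na g\ran+\lan\curl\tilde v,\bar v\,\pa_xg\ran-\lan\bar v'',v^{(2)}g\ran.
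\end{equation}
In the first term we use
\begin{align*}
\|\tilde v\cdot\na g\|&\lesssim\|v^{(2)}\|_*\|\rho'\|\,\|\cT\psi\|_{L^\infty}+\|\rho\|_{L^\infty}\|\tilde v\|_{L^4}\|\na\cT\psi\|_{L^4}\\
&\lesssim W^{-3/2}\|\cT\psi\|_{L^\infty}F^{1/2}+W^{-1}(ED)^{1/2}.
\end{align*}
As $E^{1/2}\le W^2$, that term is bounded by $CW^{-2}\|\cT\psi\|_{L^\infty}(WFD)^{1/2}+CWD$. By \eqref{mean} and \eqref{gbounds}, the other two terms of \eqref{three} are bounded by $CW^{3/4}(ED)^{1/2}$ and $CW^{1/4}E$. Finally,
\[
|\lan\om_{\neq},\rho\cT e\ran|\lesssim W^{-1}D^{1/2}\big(\|\tilde w\|_{L^4}^2+\|\bar w\|_{L^\infty}E^{1/2}\big)\lesssim WD+W^{3/4}(ED)^{1/2}.
\]
We conclude by \eqref{absorb}.
\end{proof}

To compensate for the term $-F_u$, we set
\[
q(k,\eta)=\Big(k^2\eta+\frac{\eta^3}3\Big)\chi(W^2p),\qquad m(k,\eta)=\sgn(k)\frac qp,
\]
with $m=0$ for $k=0$. The symbol $m$ is real and even under $(k,\eta)\mapsto(-k,-\eta)$, and $|m|\lesssim\min\{|\eta|,W^{-1}\}$. We use the same letter for the multiplier, and define
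\[
M=\lan mu,b\ran=\re\sum_{k\ne0}\sgn(k)\int q\,\hat\phi\,\overline{\hat\psi}\,d\eta.
\]

\begin{lemma}\label{lem:M}
Under \eqref{H}, we have $|M|\lesssim\min\{(ED)^{1/2},\,W^{-1}E\}$ and
\[
\frac{dM}{dt}\ge\frac12F_u-\frac14F_b-C\big(WD+W^{1/4}F\big).
\]
\end{lemma}
\begin{proof}
The bounds on $M$ follow from those on $m$. By \eqref{ideal} and an integration by parts in $\eta$, the ideal linear terms contribute
\begin{equation}\label{Mlin}
\sum_{k\ne0}|k|\int\Big[\frac{\pa_\eta q}2|\hat\phi|^2+\Big(\frac{\pa_\eta q}2-\frac{2\eta q}p\Big)|\hat\psi|^2\Big]d\eta.
\end{equation}
In the region $p\le W^{-2}$ we have
\[
\pa_\eta q=p,\qquad 3p^2-8\eta q=\tfrac13(3k^2-\eta^2)^2\ge0.
\]
There the bracket is at least $\frac12|\hat u|^2-\frac14|\hat b|^2$. In the region $p\ge W^{-2}$, the bracket is $O(|\hat w|^2)$ and $|k|\le Wp$. Hence \eqref{Mlin} is at least $\frac12F_u-\frac14F_b-CWD$.

The dissipative terms equal $-(\nu+\mu)\lan m\na u,\na b\ran$. They are bounded by $CW^{-1}(\mu\nu)^{1/2}D\le CW^2D$.

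The pressure does not contribute, since $mb$ is divergence free. Each nonlinear term has the form $\pm\lan v_1\cdot\na v_2,mv_3\ran$ with $v_1,v_2,v_3\in\{u,b\}$. Since $\bar v_1\cdot\na\bar v_2=0$, it is bounded by
\begin{align*}
&\|\tilde v_1\|_{L^4}\|\na\tilde v_2\|\,\|mv_3\|_{L^4}+\big(\|\bar v_1\|_{L^\infty}\|\na\tilde v_2\|+\|\tilde v_1\|\,\|\bar v_2'\|_{L^\infty}\big)\|mv_3\|\\
&\qquad\lesssim W^{-1}E^{1/2}D+W^{3/4}(ED)^{1/2}+W^{1/4}E.
\end{align*}
It remains to use $E^{1/2}\le W^2$ and \eqref{absorb}.
\end{proof}

We next construct a quantity that dominates $\|\cT\psi\|_{L^\infty}$ and varies slowly in time. Let
\[
K=W^{-1/20},\qquad R=W^{-7/8},\qquad a(k,\eta)=(K-|k|)_+\,\chi(\eta/R),
\]
and define $Z\ge0$ by
\[
Z^2=K\|w\|^2-\lan aw,w\ran=\sum_k\int(K-a)|\hat w|^2d\eta.
\]

\begin{lemma}\label{lem:Z}
Under \eqref{H}, we have
\begin{gather}
\|\cT\psi\|_{L^\infty}\lesssim Z,\qquad Z^2\le F+KR^{-2}D,\label{Z1}\\
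\Big|\frac{d}{dt}Z^2\Big|\lesssim K\mu D+W^{7/2}D^{1/2}+W^3F^{1/2}.\label{Z2}
\end{gather}
\end{lemma}
\begin{proof}
The symbol satisfies
\[
\min\{|k|,K\}\le K-a\le\min\{K,\ |k|+K\mathbf 1_{|\eta|>R}\}.
\]
It vanishes on the Fourier support of $\bar w$, because $R\ge W^{-1/2}$. This gives the second bound in \eqref{Z1}. For the first, \eqref{trace} yields
\[
\|\cT\psi\|_{L^\infty}\lesssim\sum_{0<|k|\le1/W}|k|^{-1/2}\|b_k\|_{L^2_y}\lesssim\Big(\sum_{0<|k|\le1/W}\frac1{|k|\min\{|k|,K\}}\Big)^{1/2}Z.
\]
The last sum is at most $C(1+K^{-1}\log W^{-1})\le C$.

We turn to \eqref{Z2}. The dissipative terms are bounded by $2K\mu D$. The remaining terms conserve $\|w\|^2$, so we only need their contribution to $\frac d{dt}\lan aw,w\ran$. By \eqref{ideal}, the ideal linear terms give
\[
2\sum_{k\ne0}k\int\pa_\eta a\,\re\big(p\hat\psi\overline{\hat\phi}\big)d\eta.
\]
The function $k\pa_\eta a$ is $O(K^2/R)$ and is supported in $|\eta|\ge R$. So this expression is bounded by
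\[
CK^2R^{-2}(ED)^{1/2}\le CW^{33/20}W^2D^{1/2}\le CW^{7/2}D^{1/2}.
\]
After an integration by parts, each nonlinear term is a constant multiple of
\[
\lan v_1^{(1)}v_2,\pa_xav_3\ran+\lan v_1^{(2)}v_2,\pa_yav_3\ran,\qquad v_1,v_2,v_3\in\{u,b\}.
\]
Since $av_3$ has $O(K)$ horizontal modes,
\[
\|\pa_xav_3\|_{L^\infty}\lesssim K^{5/2}\|w_{\neq}\|_{H^1}\lesssim K^{5/2}D^{1/2},\qquad\|\pa_yav_3\|_{L^2_yL^\infty_x}\lesssim K^{3/2}R\,\ep.
\]
Using $\|v_1^{(2)}\|_*\lesssim F^{1/2}$, we bound the nonlinear terms by
\[
C\ep^2\big(K^{5/2}D^{1/2}+K^{3/2}RF^{1/2}\big).
\]
This suffices, because $\ep^2\le W^4$, $K^{5/2}=W^{-1/8}$ and $K^{3/2}R=W^{-19/20}$.
\end{proof}

\begin{proposition}\label{prop:main}
There are absolute constants $W_0,c_0,C_0>0$ such that, under \eqref{H}, the functional
\[
\cG=\frac{V+3M}{1+W^{-4}Z^2}
\]
satisfies
\begin{equation}\label{main}
|\cG|\le C_0W^{-3/2}E,\qquad\frac{d\cG}{dt}\ge c_0E-C_0WD.
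\end{equation}
\end{proposition}
\begin{proof}
Put $Q=V+3M$ and $\theta=(1+W^{-4}Z^2)^{-1}\in(0,1]$, so that $\cG=\theta Q$. Lemmas \ref{lem:V} and \ref{lem:M} give the first bound in \eqref{main}. With $E\le W^4$, they also give
\begin{equation}\label{Qsize}
|Q|\lesssim\min\{W^{5/2},\,W^{3/2}D^{1/2}\}.
\end{equation}
By the same lemmas and \eqref{Z1},
\[
\frac{dQ}{dt}\ge\frac14F-C\big(WD+W^{1/4}F+\theta^{-1/2}(WFD)^{1/2}\big).
\]
If $W_0$ is small, Young's inequality yields
\[
\theta\frac{dQ}{dt}\ge\frac18\theta F-CWD.
\]
Next, $|\frac{d\theta}{dt}|=\theta^2W^{-4}|\frac d{dt}Z^2|$. We multiply the first term of \eqref{Z2} by the first bound in \eqref{Qsize}, and the other two terms by the second bound. This gives
\[
\Big|Q\frac{d\theta}{dt}\Big|\lesssim\theta^2\big(K\mu W^{-3/2}D+WD+(WFD)^{1/2}\big).
\]
Here $K\mu W^{-3/2}\le W$, since $\mu\le W^3$. Therefore
\begin{equation}\label{thetaF}
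\frac{d\cG}{dt}\ge\frac1{16}\theta F-CWD.
\end{equation}

It remains to show that $E\le3\theta F+WD$. If $KR^{-2}D\ge W^4$, then
\[
WD\ge W^5R^2K^{-1}=W^{33/10}\ge W^4\ge E.
\]
Otherwise \eqref{Z1} gives
\[
\theta F\ge\frac F{2+W^{-4}F}\ge\frac13\min\{F,W^4\},
\]
while $E\le\min\{F,W^4\}+WD$ by \eqref{EFD}. In both cases the claim holds, and \eqref{thetaF} implies \eqref{main}.
\end{proof}

\section{The proof of Theorems \ref{Th1}--\ref{Th3}}
Unlike the total energy, $E$ need not decrease, since $\tilde w$ can draw energy from $\bar w$. We estimate this exchange in Subsection \ref{sec:exchange}. The upper bounds are proved in Subsection \ref{sec:upper} and the lower bounds in Subsection \ref{sec:lower}.

\subsection{The estimate for the exchange of energy}\label{sec:exchange}
In this subsection we assume
\begin{equation}\label{H2}
\mu=\nu=W^3,\qquad W\le W_0,\qquad\ep\le\delta W^2,\qquad0<\delta\le1.
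\end{equation}
Errors will be measured by $\cR=W^2E+W^3D$. Young's inequality gives
\begin{equation}\label{Young}
W^{2+s}E^{1-s}D^s\le\cR,\qquad0\le s\le1.
\end{equation}

\begin{proposition}\label{prop:exchange}
Under \eqref{H2}, there is a $C^1$ function $\cN(t)$ such that
\[
|\cN|\le C_1W^{3/4}E,\qquad\frac d{dt}(E+\cN)+2W^3D\le C_1\delta\cR,
\]
where $C_1$ is an absolute constant.
\end{proposition}

We first identify the exchange terms. Let $\sigma=(b^{(1)}b^{(2)}-u^{(1)}u^{(2)})_0$. Averaging \eqref{pert} in $x$ gives
\begin{equation}\label{zero}
\pa_tu_0=\nu u_0''+\sigma',\qquad\pa_tb_0=\mu b_0''-e_0'.
\end{equation}
By incompressibility,
\begin{equation}\label{flux}
\sigma'=(b^{(2)}j-u^{(2)}\om)_0,\qquad e_0=(u^{(2)}\psi)_0'.
\end{equation}
Both $\sigma$ and $e_0$ are quadratic in $w_{\neq}$, because $u^{(2)}$ and $b^{(2)}$ have zero average. Lemma \ref{lem:basic} therefore gives
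\begin{equation}\label{fluxbounds}
\begin{gathered}
\|(\sigma,e_0)\|_{L^1}\lesssim E\le\delta^2W^4,\qquad\|e_0'\|\lesssim\|w_{\neq}\|_*\|\na w_{\neq}\|\lesssim E^{1/4}D^{3/4},\\
\|(\sigma,e_0)\|+\|\psi\,w_{\neq}\|\lesssim E^{1/2}\|w_{\neq}\|_*\lesssim W^2(ED)^{1/4}.
\end{gathered}
\end{equation}
We subtract the energy balance of $\bar w$, obtained from \eqref{zero}, from \eqref{energy}. The result is
\begin{equation}\label{Ebalance}
\frac{dE}{dt}+2W^3D=-2\lan\bar u,\sigma'\ran+2\lan\bar b'',u^{(2)}\psi\ran.
\end{equation}
The next two lemmas treat the two terms on the right.

\begin{lemma}\label{lem:N1}
Let $\alpha(t,y)=\int_0^1\bar u'(t,sy)\,ds$ and $\cN_1=\lan\alpha\psi,\om\ran$. Under \eqref{H2},
\[
|\cN_1|\lesssim W^{3/4}E,\qquad\Big|\frac{d\cN_1}{dt}-\lan\bar u,\sigma'\ran\Big|\lesssim\delta\cR.
\]
\end{lemma}
\begin{proof}
By \eqref{mean},
\begin{equation}\label{alpha}
\|\pa_y^n\alpha\|_{L^\infty}\lesssim\delta W^{\frac54-\frac n2},\qquad n=0,1,2.
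\end{equation}
This bounds $\cN_1=-\lan\na(\alpha\psi),\na\phi\ran$ as claimed.

We have $y\alpha=\bar u-\bar u(t,0)$, $\pa_x\phi=-u^{(2)}$ and $\pa_x\psi=-b^{(2)}$. By \eqref{flux}, the ideal linear terms in $\frac d{dt}\cN_1$ add up to
\[
\lan y\alpha,b^{(2)}j-u^{(2)}\om\ran=\lan\bar u-\bar u(t,0),\sigma'\ran=\lan\bar u,\sigma'\ran.
\]
We show that all other terms are $O(\delta\cR)$.

The dissipative terms are $\nu\lan\alpha\De\psi+\De(\alpha\psi),\om_{\neq}\ran=O(\delta W^3D)$. By \eqref{zero}, \eqref{mean} and \eqref{fluxbounds},
\[
\|\pa_t\alpha\|_{L^\infty}\le\|\nu\bar u'''+\Pi\sigma''\|_{L^\infty}\lesssim\delta W^{13/4}+W^{-3/2}\|\sigma\|_{L^1}\lesssim\delta W^{5/2}.
\]
Hence $|\lan(\pa_t\alpha)\psi,\om\ran|\lesssim\delta W^{5/2}(ED)^{1/2}\le\delta\cR$.

The nonlinear terms are
\[
\mathrm I=-\lan\alpha e_{\neq},\om\ran+\lan\om,u\cdot\na(\alpha\psi)\ran-\lan j,b\cdot\na(\alpha\psi)\ran.
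\]
Since $u\cdot\na\psi=e-b_0u^{(2)}$ and $b\cdot\na\psi=-b_0b^{(2)}$, they reduce to
\[
\mathrm I=\lan\alpha'\psi,u^{(2)}\om-b^{(2)}j\ran+\lan\alpha e_0,u_0'\ran-\lan(\alpha b_0)',\sigma\ran.
\]
Insert $u=\bar u+\tilde u$ and $b=\bar b+\tilde b$. Using $(\psi b^{(2)})_0=0$ and \eqref{flux}, we obtain $\mathrm I=\mathrm I_1+\mathrm I_2$, where
\begin{align*}
\mathrm I_1&=\lan\alpha'\psi,u^{(2)}\curl\tilde u-b^{(2)}\curl\tilde b\ran+\lan\alpha e_0,\tilde u_0'\ran-\lan(\alpha\tilde b_0)',\sigma\ran,\\
\mathrm I_2&=-\lan\alpha\bar u'',u^{(2)}\psi\ran-\lan(\alpha\bar b)',\sigma\ran.
\end{align*}
By \eqref{alpha}, \eqref{fluxbounds} and \eqref{mean},
\[
|\mathrm I_1|\lesssim\delta W^{3/4}\cdot W^2(ED)^{1/4}\cdot D^{1/2},\qquad|\mathrm I_2|\lesssim\delta(W^2+W^{5/2})E.
\]
We conclude by \eqref{Young} with $s=3/4$ and $s=0$.
\end{proof}

The coefficient $J=\bar b''$ in the second exchange term need not vanish on the neutral line, so we cannot simply divide it by $y$. Set
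\[
L=W^{4/5},\qquad\zeta(y)=\tfrac12y^2\chi(y),\qquad\beta(t,y)=\frac{J(t,y)-J(t,0)\,\zeta''(y/L)}y.
\]
The function $\beta$ is smooth, because $\zeta''=1$ on $[-1,1]$.

\begin{lemma}\label{lem:N2}
Let $\cN_2=\lan\beta\psi,\psi\ran$. Under \eqref{H2},
\[
|\cN_2|\lesssim W^{3/4}E,\qquad\Big|\frac12\frac{d\cN_2}{dt}+\lan J,u^{(2)}\psi\ran\Big|\lesssim\delta\cR.
\]
\end{lemma}
\begin{proof}
By \eqref{vort} and the definition of $\beta$,
\begin{equation}\label{N2id}
\frac12\frac{d\cN_2}{dt}+\lan J,u^{(2)}\psi\ran=\frac12\lan(\pa_t\beta)\psi,\psi\ran+J(t,0)\lan\zeta''(y/L),u^{(2)}\psi\ran+\lan\beta\psi,\nu\De\psi-e\ran.
\end{equation}

\noindent\textbf{Step 1.} The size of $\cN_2$ and the term with $\pa_t\beta$. By \eqref{mean}, \eqref{zero} and \eqref{fluxbounds},
\[
\|J\|_A\lesssim\delta W^{3/4},\qquad\|\pa_tJ\|_A\lesssim\nu\|\pa_y^4\bar b\|_A+W^{-2}\|e_0\|_{L^1}\lesssim\delta W^2.
\]
Dilation invariance gives $\|y\beta\|_A\lesssim\|J\|_A$ and $\|y\pa_t\beta\|_A\lesssim\|\pa_tJ\|_A$. Moreover $\|(\psi^2)_0\|_{H^1}\lesssim\|\psi\|_*\|\psi\|_{H^1}\lesssim E$. Lemma \ref{lem:pv} now yields
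\[
|\cN_2|\lesssim W^{3/4}E,\qquad|\lan(\pa_t\beta)\psi,\psi\ran|\lesssim\delta W^2E.
\]

\noindent\textbf{Step 2.} The term near the neutral line. We integrate by parts twice and use \eqref{flux}, \eqref{fluxbounds} and $L^{5/2}=W^2$:
\[
|J(t,0)\lan\zeta''(y/L),u^{(2)}\psi\ran|=L^2|J(t,0)\lan\zeta(y/L),e_0'\ran|\lesssim\delta W^{11/4}E^{1/4}D^{3/4}\le\delta\cR.
\]

\noindent\textbf{Step 3.} The last term of \eqref{N2id}. For $|y|\le L$ we have $|\beta|\le\|J'\|_{L^\infty}\lesssim\delta W^{1/4}\le\delta W^{3/4}/L$. For $|y|\ge L$ we have $|\beta|\lesssim\delta W^{3/4}/|y|$. Hence
\[
\|\beta\|\lesssim\delta W^{3/4}L^{-1/2}=\delta W^{7/20}.
\]
In particular, $\nu|\lan\beta\psi,\De\psi\ran|\lesssim\nu\|\beta\|\,\|\psi\|_*D^{1/2}\lesssim\delta W^3D$. Next, write
\[
e=\big(u^{(2)}b^{(1)}_{\neq}-u^{(1)}_{\neq}b^{(2)}\big)+b_0u^{(2)}-u_0b^{(2)}.
\]
The last piece does not contribute, since $(\psi b^{(2)})_0=0$. The first contributes at most
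\[
C\|\beta\|\,\|\psi\|_{L^\infty}\|w_{\neq}\|_*\|w_{\neq}\|\lesssim\delta W^{\frac7{20}}\cdot E^{\frac25}D^{\frac1{10}}\cdot(ED)^{\frac14}\cdot W^2=\delta W^{2+\frac7{20}}E^{\frac{13}{20}}D^{\frac7{20}}.
\]
The second contributes at most
\[
C\|\beta\|\,\|b_0\|\,\|u^{(2)}\|_*\|\psi\|_*\lesssim\delta W^{2+\frac7{20}}E^{\frac34}D^{\frac14}.
\]
Both are $O(\delta\cR)$, by \eqref{Young} with $s=7/20$ and $s=1/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exchange}]
Take $\cN=2\cN_1+\cN_2$, and combine \eqref{Ebalance} with Lemmas \ref{lem:N1} and \ref{lem:N2}.
\end{proof}

\subsection{The proof of Theorems \ref{Th1} and \ref{Th2}}\label{sec:upper}
We approximate $w^{in}$ in $L^2$ by smooth, rapidly decaying data of the same norm. By Lemma \ref{lem:wp}, it is enough to prove the estimates for such data.

\begin{proof}[Proof of Theorem \ref{Th1}]
Take $W=\nu^{1/3}$, $\gamma=1/(2C_0)$, and
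\[
\mathcal L=E+\cN-\gamma W^2\cG.
\]
By Propositions \ref{prop:main} and \ref{prop:exchange}, $|\mathcal L-E|\lesssim W^{1/2}E$. Thus $E/2\le\mathcal L\le2E$ if $\nu_0$ is small. The same propositions give
\[
\frac{d\mathcal L}{dt}\le-\frac32W^3D-\gamma c_0W^2E+C_1\delta(W^2E+W^3D).
\]
Fix $\delta\le1$ with $C_1\delta\le\frac12\min\{1,\gamma c_0\}$, and put $c=\gamma c_0/8$. Then
\[
\frac{d\mathcal L}{dt}+2c\nu^{2/3}\mathcal L+\nu D\le0.
\]
Integrating, we obtain
\[
\frac12e^{2c\nu^{2/3}t}E(t)+\nu\int_0^te^{2c\nu^{2/3}s}D(s)\,ds\le2E(0)\le2\ep^2.
\]
The theorem follows, since $\|w_{\neq}\|^2\le E$ and $\|\na w_{\neq}\|^2\le D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Take $W=\max\{\ell,\ep^{1/2}\}$. If $W>W_0$, then \eqref{relax} follows from $\|w_{\neq}\|\le\|\na w\|$ and \eqref{energy}. If $W\le W_0$, then \eqref{H} holds. We integrate \eqref{main} and use \eqref{EFD} to get
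\[
\int_0^\infty E\,dt\lesssim W^{-3/2}\ep^2+\frac{W\ep^2}\mu\lesssim\frac{W\ep^2}\mu,
\]
where the last step uses $\mu\le W^3$.
\end{proof}

\subsection{The proof of Theorem \ref{Th3}}\label{sec:lower}
Here $\ep$ is a fixed multiple of $\lambda$, and $\psi|_{t=0}=-\lambda\chi(y)\cos x$. The identities \eqref{vort} and \eqref{zero} hold for all $\mu,\nu>0$.

\smallskip\noindent\textbf{Step 1.} The proof of (i), following \cite{MZ}.
Define
\[
\Phi=-\frac{y^2}2-\psi-\int_0^t(\mu b_0'-e_0)\,ds.
\]
By \eqref{vort} and \eqref{zero}, we have $\na^\perp\Phi=-B$ and $\pa_t\Phi+u\cdot\na\Phi=-\mu j$. For $z\ge0$, let $\cC_z(t)=\|(\Phi-z\lambda)_+\|$. Then $|\frac d{dt}\cC_z^2|\le2\mu\|j\|\cC_z$. For $t\le c\ep^{1/2}/\mu$, the identity \eqref{energy} gives
\begin{equation}\label{drift}
|\cC_z(t)-\cC_z(0)|\le(\mu t)^{1/2}\ep\lesssim c^{1/2}\lambda^{5/4}.
\end{equation}
Put $c_*=\|(1-y^2/2)_+\|$. For $\lambda\le1/2$, scaling gives
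\[
\cC_z(0)^2=c_*^2\lambda^{5/2}\frac1{2\pi}\int_\T(\cos x-z)_+^{5/2}dx.
\]
In particular $\cC_0(0)^2\le\frac14c_*^2\lambda^{5/2}$. If $c$ is small, \eqref{drift} implies
\begin{equation}\label{levels}
\cC_0(t)^2\le\tfrac13c_*^2\lambda^{5/2},\qquad\cC_{9/10}(t)^2\gtrsim\lambda^{5/2}.
\end{equation}

Let $h=\Phi_0(t,0)$. We have $\Phi_0'=-y-b_0$ and $|\int_0^yb_0|\le\ep|y|^{1/2}\le y^2/4+C\lambda^{4/3}$. Therefore
\[
h-C\lambda^{4/3}-y^2\le\Phi_0\le h+C\lambda^{4/3}-y^2/4.
\]
Jensen's inequality gives $\|(\Phi_0)_+\|\le\cC_0(t)$, and hence
\[
2^{-1/2}(h-C\lambda^{4/3})_+^{5/2}\le\tfrac13\lambda^{5/2}.
\]
Since $\sqrt2/3<(3/4)^{5/2}$, we get $h\le\frac34\lambda+C\lambda^{4/3}$. For small $\ep_0$, it follows that $\Phi_0\le\frac45\lambda-y^2/4$. Consequently,
\[
\Big(\Phi-\frac9{10}\lambda\Big)_+\le\Big(|\psi|-\frac\lambda{10}-\frac{y^2}4\Big)_+\lesssim\frac{\psi^2}{\lambda+y^2}.
\]
By Lemma \ref{lem:basic}, this yields $\cC_{9/10}(t)^2\lesssim\lambda^{-3/2}\|b_{\neq}(t)\|^4$. Comparing with \eqref{levels}, we obtain $\|b_{\neq}(t)\|\gtrsim\lambda$.

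\smallskip\noindent\textbf{Step 2.} The proof of (ii).
Choose $\kappa\in C_c^\infty(-1,1)$ with $\int\kappa=1$ and $\int y\kappa=\int y^2\kappa=0$. Then $y\kappa=\kappa_1''$ for some $\kappa_1\in C_c^\infty(-1,1)$. Set
\[
I(t)=\ell^{-1}\lan\psi,\kappa(y/\ell)\cos x\ran.
\]
We have $I(0)=-\pi\lambda$ and $|I|\lesssim\|\psi\|_*\lesssim\|b_{\neq}\|$. Since $y\kappa(y/\ell)=\ell^3\pa_y^2[\kappa_1(y/\ell)]$, the equation \eqref{vort} gives
\[
\frac{dI}{dt}=\ell^2\lan\pa_y^2\phi,\kappa_1(y/\ell)\sin x\ran+\ell^{-1}\lan\mu j-e,\kappa(y/\ell)\cos x\ran.
\]
Thus
\[
\Big|\frac{dI}{dt}\Big|\lesssim\ell^{5/2}\|\na u\|+\mu\ell^{-1/2}\|\na b\|+\ell^{-1}\ep^2.
\]
Using \eqref{energy}, the identity $\ell^5/\nu=\mu/\ell$ and the assumption $\ep\le\mu$, we find
\[
|I(t)-I(0)|\lesssim\ep\Big(\Big(\frac{\mu t}\ell\Big)^{1/2}+\frac{\mu t}\ell\Big).
\]
So $|I(t)|\ge\pi\lambda/2$ for $t\le c\ell/\mu$ with $c$ small, which proves (ii).\qed

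\appendix
\section{Some basic estimates}

\begin{lemma}\label{lem:wp}
Let $\mu,\nu>0$ and $w^{in}\in L^2$. Then \eqref{pert} has a unique solution in
\[
C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1).
\]
It satisfies \eqref{energy}, and on bounded time intervals it depends continuously on $w^{in}$ in this space. If $w^{in}$ is smooth and decays rapidly in $y$ with all its derivatives, then so does the solution, locally uniformly in time.
\end{lemma}
\begin{proof}
This is the classical two-dimensional theory (see \cite{ST}), and we only explain why the unbounded coefficient is harmless. The pressure solves
\[
\De P=2\pa_xb^{(2)}+\na\cdot\na\cdot(b\otimes b-u\otimes u),
\]
which does not contain $y$. The terms $y\pa_xb$ and $y\pa_xu$ cancel in every energy estimate whose weight depends only on $y$. Their commutators with derivatives have constant coefficients.

For smooth data, replace the background profile $y$ in the linear terms by $n\tanh(y/n)$. The usual Sobolev estimates hold on bounded time intervals, uniformly in $n$. They also hold with polynomial weights in $y$, since the kernel of $\De^{-1}$ on nonzero modes decays exponentially. Letting $n\to\infty$ gives a smooth, rapidly decaying solution. It satisfies \eqref{energy}, because $\lan b^{(2)},u^{(1)}\ran-\lan u^{(2)},b^{(1)}\ran$ is the integral of the Jacobian of $\phi$ and $\psi$, which vanishes.

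For the difference of two solutions, use the weight $\chi(y/n)^2$ and let $n\to\infty$. Ladyzhenskaya's and Gronwall's inequalities then give uniqueness and continuous dependence. Existence for $L^2$ data follows by density.
\end{proof}

\begin{lemma}\label{lem:basic}
For $f\in H^1(\Omega)$, we have $\|f\|_{L^4}^2+\|f\|_*^2\lesssim\|f\|\,\|f\|_{H^1}$. In the notation of Section \ref{sec:apriori},
\begin{gather*}
\|\tilde w\|_{L^4}+\|w_{\neq}\|_*\lesssim(ED)^{1/4},\qquad\|(u^{(2)},b^{(2)})\|_*\lesssim F^{1/2},\qquad\|\psi\|_{L^\infty}\lesssim E^{2/5}D^{1/10},\\
\|\psi\|_*+\|\psi\|_{L^\infty_yL^4_x}+\|\psi\|_{L^2_yL^\infty_x}\lesssim\|b_{\neq}\|\le\min\{E,F\}^{1/2}.
\end{gather*}
\end{lemma}
\begin{proof}
The first statement combines Ladyzhenskaya's inequality with $\|f\|_*^2\le2\|f\|\,\|\pa_yf\|$. It applies to $\tilde w$ and $w_{\neq}$, whose $H^1$ norms are $O(D^{1/2})$. For $k\ne0$,
\begin{equation}\label{trace}
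|k|\,\|\psi_k\|_{L^\infty_y}^2\le2|k|\,\|\psi_k\|_{L^2_y}\|\psi_k'\|_{L^2_y}\le\|b_k\|_{L^2_y}^2,
\end{equation}
and the same holds for $\phi_k$ and $u_k$. Multiplying by $|k|$ and summing gives the bound on $(u^{(2)},b^{(2)})$. Summing \eqref{trace} as it stands bounds $\psi$ in $L^\infty_yH^{1/2}_x$, which embeds in $L^\infty_yL^4_x$. The bound in $L^2_yL^\infty_x$ follows from $\|\psi\|_{L^\infty_x}\lesssim\|\pa_x\psi\|_{L^2_x}$. Finally,
\[
\|\psi\|_{L^\infty}\lesssim\|\psi\|_{H^{6/5}}\le\|\psi\|_{H^1}^{4/5}\|\psi\|_{H^2}^{1/5}\lesssim E^{2/5}D^{1/10}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pv}
Let $\beta$ be a smooth function on $\R$ with $\|y\beta\|_A<\infty$, and let $h$ be a Schwartz function. Then
\[
\Big|\int_\R\beta h\,dy\Big|\lesssim\|y\beta\|_A\|h\|_{H^1(\R)}.
\]
\end{lemma}
\begin{proof}
The integral is the action of $\mathrm{p.v.}\frac1y$ on $y\beta h$. This distribution has a bounded Fourier transform, so the integral is bounded by $C\|y\beta h\|_A\lesssim\|y\beta\|_A\|h\|_A$. By the Cauchy--Schwarz inequality, $\|h\|_A\lesssim\|h\|_{H^1}$.
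\end{proof}

\end{document}
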